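\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}[section]
\def\Pf{\noindent{\bf Proof.\ }}
\def\qed{\hfill$\Box$\medskip}
\def\R{\mathbf R}\def\C{\mathbf C}\def\N{\mathbf N}\def\Z{\mathbf Z}\def\K{\mathbf K}
\def\g{\mathfrak g}\def\fa{\mathfrak a}\def\fm{\mathfrak m}\def\fn{\mathfrak n}
\def\ft{\mathfrak t}\def\fh{\mathfrak h}\def\fs{\mathfrak s}
\def\so{\mathfrak{so}}\def\su{\mathfrak{su}}\def\e{\epsilon}
\begin{document}
\title{Representations of connected groups in Pontryagin spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The irreducible representations of connected locally compact groups in infinite dimensional Pontryagin spaces of positive index are classified. Up to a finite dimensional unitary factor, each of them comes from the universal cover of $SO_0(n,1)$ or of $SU(n,1)$. It belongs to the spherical principal series in the first case. In the second it belongs to the scalar holomorphic or antiholomorphic series or, for $n=1$, to a two parameter series. The parameters and the indices are determined by the signs of the inner product on the modes of the compact gauge and rotation groups. The analysis extends to real spaces and answers a question of Monod and Py: for $n\ge3$, the isometry group of real hyperbolic $n$-space has an irreducible representation in $O(p,\infty)$, $p\ge1$, exactly when $p=\binom{n-1+r}{r}$ for an integer $r\ge 0$.
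\end{abstract}

\noindent Keywords: Pontryagin spaces, Irreducible representations, Infinite dimensional hyperbolic spaces

\noindent MSC: 22E46, 22D12, 46C20, 47B50

\section{Introduction}

The simplest step beyond unitary representations is to allow the invariant inner product a finite number of negative squares. Such representations, in Pontryagin spaces, were studied by Naimark and Ismagilov in the sixties \cite{N,NI}, and Ismagilov treated the Lorentz group \cite{I}. They have reappeared in geometry as isometric actions on the infinite dimensional symmetric spaces of finite rank proposed by Gromov \cite{Gr}. Examples are obtained by analytic continuation of unitary series of groups of real rank one \cite{S,JW,DP}.

For the isometry group of real hyperbolic $n$-space, Monod and Py \cite{MP} classified the irreducible representations in $O(1,\infty)$. They also excluded some small indices $p$, and asked for the classification in $O(p,\infty)$ for every $p$. The value $p=2$ was excluded for $n\ge3$ by Py and S\'anchez \cite{PS}. For $SU(n,1)$, families of index one were constructed by Monod \cite{Mo} and, for $n=1$, by Ruiz Stolowicz \cite{RS}. In higher rank the closest result is Duchesne's superrigidity theorem for cocompact lattices \cite{D}, proved with harmonic maps. As far as we know, the classification has remained open for $SO_0(n,1)$ with general $n$ and $p$, and for $SU(n,1)$ even in index one. In this note we obtain it for all connected locally compact groups and all indices.

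One step of our proof resembles the method by which Mnatsakanova, Morchio, Strocchi and Vernov \cite{MMSV} classified holomorphic Krein representations of the Heisenberg algebra. They reduce to a few normal forms and take Fourier components along the gauge group. Invariance then fixes the inner product on these components in terms of Gamma functions, whose signs give the signature. Here a similar count of signs is applied to the kernel of inner products between translates of an eigenvector of a minimal parabolic subgroup. The requirement that one sign occur only finitely often leaves a short list.

The steps are the following: {\em i)} a minimal parabolic subgroup has a finite dimensional invariant subspace in the representation space itself; {\em ii)} only one noncompact simple factor can act, and it has real rank one; {\em iii)} for scalar kernels on spheres, the gauge decomposition decides when the index is finite; {\em iv)} restriction to subalgebras $\so(3,1)$ and $\su(2,1)$ rules out all the other kernels, as well as $\mathfrak{sp}(n,1)$, $n\geq 2$, and $\mathfrak f_{4(-20)}$.

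The kernels are those of Knapp and Stein \cite{KS}, and their eigenvalues are essentially in \cite{JW}. The use of centralizers in step {\em ii)} is borrowed from Margulis' proof of superrigidity \cite{Ma}, and reduction to $SU(2,1)$ is a device of Helgason. The representations in the list are known ones; our claim is that there are no others. Semisimple groups are treated in Sect.~3, general groups and real spaces in Sect.~4.

\section{Eigenvectors of parabolic subgroups}

A {\bf Pontryagin space} $\Pi$ of {\bf index} $\kappa$ is a Hilbert space with an inner product $[u,v]=(Ju,v)$, where $J=J^*=J^{-1}$ and $\kappa=\dim\ker(J+1)<\infty$. Spaces are complex until Sect.~4, inner products are linear in the first argument, and $0\in\N$. A subspace is {\em neutral} if the inner product vanishes on it. We use the following standard facts; see \cite{IKL} for (P1) and (P2), \cite{N} for (P3) and \cite{ADRS} for (P4).

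\begin{itemize}
\item[(P1)] A subspace on which $[u,u]\le0$ has dimension at most $\kappa$. Hence a subspace on which the inner product has finite rank is finite dimensional. A closed nondegenerate subspace is a Pontryagin space and has an orthogonal complement.
\item[(P2)] One has $u_i\to u$ iff $[u_i,u_i]\to[u,u]$ and $[u_i,y]\to[u,y]$ for all $y$ in a total set. An isometry between dense subspaces of Pontryagin spaces extends to an isometric isomorphism.
\item[(P3)] If $\kappa\ge1$, a commuting family of bijective isometries has a common eigenvector $u$ with $[u,u]\le0$. A bounded operator which is selfadjoint for $[\,,]$ also has an eigenvector.
\item[(P4)] If the maximal number of negative eigenvalues of the finite Gram matrices of a hermitian kernel is $\kappa<\infty$, the kernel is the Gram kernel of a total family in a Pontryagin space of index $\kappa$.
\end{itemize}

\begin{Definition}
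A {\bf representation} is a strongly continuous homomorphism $\pi$ into the bijective isometries of a Pontryagin space $\Pi$. It is {\bf proper} if $\kappa\ge1$, $\dim\Pi=\infty$, and there is no closed invariant subspace other than $0$ and $\Pi$. Equivalence means equivalence by an isometric isomorphism.
\end{Definition}

The next statement is essentially due to Naimark (see \cite{NI}).

\begin{Proposition}
Let $\pi$ be a representation of a connected Lie group $G$ with $\kappa\ge1$, and $R$ a connected solvable normal Lie subgroup. Then $R$ has a common eigenvector $u$ with $[u,u]\le0$, and the joint eigenspace containing any such $u$ is $G$-invariant.
\end{Proposition}
\Pf Eigenvectors for distinct characters $\xi,\xi'$ of $R$ are orthogonal unless $\xi\bar\xi'=1$. By (P1), at most $2\kappa$ characters have a nonpositive eigenvector. Conjugation by $G$ permutes them, hence fixes them, since $G$ is connected. This is the second assertion.

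For the first, use induction on $\dim R$. Write $R=R_1\exp(\R X)$, with $R_1$ connected, normal in $R$ and of codimension one. Then $R_1$ has an $R$-invariant joint eigenspace $V$ containing a nonzero nonpositive vector. If $V\cap V^\perp\ne0$, this subspace is invariant, neutral and finite dimensional, so it contains an eigenvector of $\exp(\R X)$. Otherwise $V$ is a Pontryagin space of positive index and (P3) applies. \qed

For the rest of this section $G$ is semisimple and simply connected, and $\pi$ is proper. We use the structure theory of \cite{K}. Let $P=MAN$ be a minimal parabolic subgroup and $\bar N$ the opposite of $N$. The center $Z$ of $G$ lies in $M$, and $M/Z$ is compact. If $w$ represents the longest element of the restricted Weyl group, the sets $\bar NP$ and $\Omega=PwP$ are open and dense. The map $(n,p)\mapsto nwp$ is an analytic diffeomorphism of $N\times P$ onto $\Omega$.

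\begin{Proposition}
There is a finite dimensional subspace $E\ne0$ of $\Pi$, irreducible under $M$ and pointwise fixed by $N$, on which $\pi(\exp H)=e^{\lambda(H)}$ for $H\in\fa$. The form $\mu=\mathrm{Re}\,\lambda$ is positive on the open positive Weyl chamber.
\end{Proposition}
\Pf By (P3) and irreducibility, $Z$ acts by scalars, necessarily of modulus one. By Proposition 1, $AN$ has a nonzero joint eigenspace, on which $N=[AN,AN]$ acts trivially. This eigenspace is $M$-invariant. Averaging the Hilbert product over $M/Z$ makes the action of $M$ unitary, and the Peter--Weyl theorem provides $E$. In particular $G$ is not compact.

For $v,v'\in E$ and $\bar n\in\bar N$ put $f(\bar n)=[\pi(\bar n)v,v']$. If $H$ is in the open chamber, then as $s\to+\infty$
\[
e^{-2s\mu(H)}f(\bar n)=f(\exp(sH)\,\bar n\,\exp(-sH))\ \longrightarrow\ [v,v'].
\]
If $\mu(H)\le0$, every such $f$ is therefore constant. The inner product then has finite rank on the span of $\pi(\bar N)E$. This span is dense, which contradicts (P1). \qed

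Let $\ft$ be maximal abelian in $\fm$, so that $\fh=\ft+\fa$ is a Cartan subalgebra. Choose positive roots of $(\g_\C,\fh_\C)$ which include the roots of $\fn_\C$. The restriction to $\fa$ of a simple root is zero or a simple restricted root. Fix a highest weight vector $v\in E$ for $\fm_\C$, let $\Lambda$ be its weight under $\fh$, and put
\begin{equation}\label{f}
f(g)=[\pi(g)v,v].
\end{equation}
Since $f(nwp)=[\pi(w)\pi(p)v,v]$, this function is analytic on $\Omega$. It cannot be a matrix coefficient of a finite dimensional representation of $G$. Indeed, the inner product would then have finite rank on the dense span of $\pi(G)v$.

\begin{Proposition}
Exactly one noncompact simple factor $G_1$ of $G$ acts nontrivially, and it has real rank one. Moreover $\pi=\pi_1\otimes\tau$, with $\pi_1$ a proper representation of $G_1$ and $\tau$ an irreducible unitary representation of the product $C$ of the compact simple factors.
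\end{Proposition}
\Pf For a simple restricted root $\alpha$, let $L_\alpha$ be the connected centralizer of $\ker\alpha\subset\fa$, and $E_\alpha$ the span of $\pi(L_\alpha)E$. The groups $L_\alpha$ generate $G$.

Suppose that $\mu$ is not a multiple of $\alpha$, and choose $H\in\ker\alpha$ with $\mu(H)\ne0$. Then $E_\alpha$ lies in an eigenspace of the isometry $\pi(\exp H)$, with eigenvalue of modulus different from one. So $E_\alpha$ is neutral, hence finite dimensional.

We claim that not all $E_\alpha$ are finite dimensional. Assume that they are, and let $\g_\C$ act on analytic germs at $w$ by left invariant vector fields. For $X$ in the complexified Lie algebra of $P$ or of an $L_\alpha$ one has
\[
(X^mf)(g)=[\pi(g)\,d\pi(X)^mv,v].
\]
Thus the germ of $f$ has weight $\Lambda$ and is killed by the positive root vectors. It is also killed by a power of each negative simple root vector. A highest weight module whose generator has this property is finite dimensional, so $U(\g_\C)f$ integrates to a finite dimensional representation $\rho$ of $G$. The matrix coefficient $\phi(g)=(\rho(w^{-1}g)f)(w)$ has the same Taylor series as $f$ at $w$.

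The interior $O$ of the set $\{f=\phi\}$ is therefore nonempty. For $g\in O$, the function $l\mapsto(f-\phi)(gl)$ is analytic on $L_\alpha$, because $\dim E_\alpha<\infty$. It vanishes near the identity, hence everywhere. So $OL_\alpha=O$ for all $\alpha$, and $O=G$. This was excluded after eq.~(\ref{f}), and the claim follows.

Consequently $\mu=c\alpha$ for some simple $\alpha$, and $c>0$ by Proposition 2. Let $\alpha'\ne\alpha$ be another simple restricted root, with coroot $H'$. Any nonzero $X\in\g_{\alpha'}$ belongs to an $\mathfrak{sl}_2$-triple $(X,H',Y)$, where $Y$ is a multiple of the image of $X$ under the Cartan involution. The space $E$ consists of highest weight vectors for this triple in the finite dimensional module $E_{\alpha'}$. Hence $\lambda(H')\in\N$. On the other hand $\mu(H')=c\,\alpha(H')\le0$. It follows that $\alpha(H')=0=\lambda(H')$ and that $Y$ kills $E$.

So $\alpha$ is orthogonal to all the other simple restricted roots, and belongs to a simple factor $G_1$ of real rank one. Each other noncompact simple factor is generated by the spaces $\g_{\pm\alpha'}$ and fixes $E$ pointwise. Its fixed vectors form a closed invariant subspace, so it acts trivially.

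Finally, the isotypic components for $C$ are closed and invariant, so there is only one, of type $\tau$ say. Then $\Pi=\mathrm{Hom}_C(\tau,\Pi)\otimes\tau$. By Schur's lemma the inner product is the product of one on the first factor and of the invariant scalar product of $\tau$. The first factor is a proper representation of $G_1$. \qed

\section{Gauge modes of invariant kernels}

In this section $G$ is the universal cover of $SO_0(n,1)$, with $n\ge3$ and $\K=\R$, or of $SU(n,1)$, with $n\ge1$ and $\K=\C$. Recall that $\so(2,1)\simeq\su(1,1)$. Let $S$ be the unit sphere of $\K^n$, with normalized measure, and $(x|y)=\sum x_i\bar y_i$. The linear action on $\K^{n+1}$ defines an action on $S$ and a cocycle $j$:
\[
g(x,1)=j(g,x)\,(gx,1),\qquad 1-(gx|gy)=\frac{1-(x|y)}{j(g,x)\overline{j(g,y)}}.
\]
Since $G$ is simply connected, $\log j$ is defined by continuity from $\log j(1,x)=0$. We take for $P$ the stabilizer of $o=(1,0,\dots,0)$, and for $A$ the group of boosts $h_s$ with $j(h_s,x)=\cosh s+x_1\sinh s$.

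For real $a,b$ with $t\equiv a+b>0$, and $a=0$ if $\K=\R$, put
\begin{equation}\label{k}
k(x,y)=(1-(x|y))^b\,(1-(y|x))^a,\qquad \chi(g,x)=j(g,x)^b\,\overline{j(g,x)}^{\,a},
\end{equation}
with principal branches in $k$ and $k(x,x)=0$. The kernel $k$ is continuous and hermitian, vanishes only on the diagonal, and satisfies
\begin{equation}\label{cov}
\chi(g,x)\overline{\chi(g,y)}\,k(gx,gy)=k(x,y).
\end{equation}

The function $\chi(\cdot,o)$ is a character of $P$, equal to $e^{st}$ on $h_s$. For $\K=\C$ and $n\ge2$, its differential takes the values $b$ and $a$ on the first and the last simple coroot, and vanishes on the others.

For $n=1$ one has $M=Z\simeq\Z$, and $\chi(\cdot,o)$ equals $e^{i\pi(a-b)}$ on a generator. Hence every character of $P$ which is unitary on $M$, trivial on $N$ and equal to $e^{st}$ on $h_s$ is obtained, and it determines $(a,b)$ up to adding $(m,-m)$, $m\in\Z$. For $n=1$ we use this freedom to assume that $a=0$, or $b=0$, or else $0<a<1$ and $b\notin\Z$.

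Let $T$ be the integral operator with kernel $k$ on $L^2(S)$.

\begin{Definition}
The kernel $k$ is {\bf admissible} if $T$ has infinite rank and all but finitely many of its nonzero eigenvalues have the same sign $\eta$. Its {\bf index} is the number of eigenvalues of sign $-\eta$, counted with multiplicity.
\end{Definition}

\begin{Proposition}
Let $r$ be the integer part of $t$. The admissible kernels and their indices $\kappa$ are the following:
\begin{itemize}
\item[{\rm(R)}] $\K=\R$, $n\ge3$, $t\notin\N$, with $\kappa=\binom{n-1+r}{r}$;
\item[{\rm(C)}] $\K=\C$, $n\ge1$, $(a,b)=(0,t)$ or $(t,0)$, $t\notin\N$, with
\[
\kappa=\sum_{0\le l\le r,\ \ l\equiv r\ {\rm mod}\ 2}\binom{n-1+l}{l};
\]
\item[{\rm(S)}] $\K=\C$, $n=1$, $0<a<1$, $2\kappa-2<b<2\kappa-1$, for any $\kappa\ge1$.
\end{itemize}
If $\K=\C$, $n\ge2$, $ab\ne0$ and $(a,b)\notin\N^2$, then $T$ has infinitely many eigenvalues of each sign.
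\end{Proposition}
\Pf Let $\K=\C$. We decompose $L^2(S)$ under the gauge transformations $x\mapsto e^{i\varphi}x$, and further under $U(n)$. The modes are the harmonic polynomials $h$ of bidegree $(p,q)$, which have charge $p-q$; for $n=1$ one has $pq=0$. For the Gaussian measure $d\gamma=\pi^{-n}e^{-|y|^2}dy$ of the Bargmann representation and $x\in S$, a shift of variables and harmonicity give
\[
\int e^{s(x|y)+s'(y|x)}\,h(y)\,d\gamma(y)=e^{ss'}s^ps'^q\,h(x).
\]
Compare the powers of $s,s'$ and integrate out the radius, using $\int|y|^{2m}d\gamma=(n)_m$, where $(z)_m=z(z+1)\cdots(z+m-1)$. The binomial expansion of $k$ then gives $Th=c_{p,q}h$, with
\begin{equation}\label{cpq}
c_{p,q}=\sum_{m\ge0}\frac{(-b)_{p+m}(-a)_{q+m}}{m!\,(n)_{p+q+m}}
=\Gamma(n)\Gamma(n+t)\,\frac{(-b)_p}{\Gamma(n+a+p)}\,\frac{(-a)_q}{\Gamma(n+b+q)}.
\end{equation}
The last equality is Gauss' formula for ${}_2F_1$ at $1$; the series converges absolutely since $n+t>0$. To justify the expansion, replace $(x|y)$ by $\varrho\,(x|y)$ with $\varrho<1$, and let $\varrho\to1$ by dominated convergence.

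For $\K=\R$ the same computation starts from $\int e^{s(x|y)}h\,d\gamma=e^{s^2/2}s^lh(x)$, with $\gamma$ the standard Gaussian measure and $h$ harmonic of degree $l$. It gives the eigenvalues
\begin{equation}\label{cl}
c_l=\sum_{m\ge0}\frac{(-t)_{l+2m}}{2^{l+2m}\,m!\,(n/2)_{l+m}}
=\frac{(-t)_l\ \Gamma(\frac n2)\,\Gamma(t+\frac{n-1}2)}{2^l\,\Gamma(\frac{n+l+t}2)\,\Gamma(\frac{n+l+t-1}2)}.
\end{equation}

If $t\in\N$, the factor $(-t)_l$ vanishes for large $l$. Otherwise its sign is $(-1)^{\min(l,r+1)}$, so the exceptional degrees are $l=r,r-2,\dots$. In the real case the harmonics of these degrees together have the dimension of the space of homogeneous polynomials of degree $r$. This gives (R). In the complex case with $a=0$, only the eigenvalues $c_{p,0}=(-t)_p/(n)_p$ can be nonzero, and the same count gives (C). The case $b=0$ is symmetric.

Let $\K=\C$ and $n\ge2$, and suppose that $a>0$ and $b\notin\N$. The factor of (\ref{cpq}) depending on $p$ is nonzero for all large $p$. Let $q\in\N$ be minimal with $n+b+q>0$. Either $q=0$ or $q\le1-n-b$, and in both cases $q<a$. Hence $c_{p,q}$ and $c_{p,q+1}$ are nonzero and of opposite signs for all large $p$. So each sign occurs infinitely often, and likewise if $b>0$ and $a\notin\N$.

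In the remaining cases we may assume $b>0$, by symmetry and because $t>0$. Then $a\in\N$, and either $a=0$ or $b\in\N$. If $a,b\in\N$, the operator $T$ has finite rank.

There remains $n=1$ with $0<a<1$ and $b\notin\Z$. By (\ref{cpq}) the mode $x^m$, $m\in\Z$, has eigenvalue
\[
c_m=\frac{(-1)^m\,\Gamma(1+t)}{\Gamma(1+a+m)\,\Gamma(1+b-m)}\ne0,\qquad \frac{c_{m+1}}{c_m}=\frac{m-b}{m+1+a}.
\]
The ratio is negative exactly for $-1\le m\le\lfloor b\rfloor$, where $\lfloor b\rfloor\ge-1$. The signs for $m\to\pm\infty$ agree iff $\lfloor b\rfloor$ is even, and then the exceptional modes are $m=0,2,\dots,\lfloor b\rfloor$. This gives (S). \qed

\begin{Proposition}
i) For every admissible $k$ there is a proper representation $\pi_k$, with the index of $k$, and a total family $\Psi_x$, $x\in S$, such that
\[
[\Psi_x,\Psi_y]=\eta\,k(x,y),\qquad \pi_k(g)\Psi_x=\chi(g,x)\Psi_{gx}.
\]
Different kernels give inequivalent representations, and the commutant of $\pi_k$ consists of scalars.

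ii) Let $k,\chi$ be as in eq.~(\ref{k}) and let $\pi$ be any representation of $G$. Suppose that a vector $v$ satisfies $\pi(p)v=\chi(p,o)v$ for $p\in P$, and $[\pi(w)v,v]\ne0$. Then one of the two signs occurs only finitely often among the eigenvalues of $T$. If $\pi$ is proper, then $k$ is admissible and $\pi$ is equivalent to $\pi_k$.
\end{Proposition}
\Pf {\em i)} Removing the $\kappa$ exceptional modes from $\eta k$ leaves a continuous positive semidefinite kernel. So the Gram matrices of $\eta k$ have at most $\kappa$ negative eigenvalues, and Riemann sums show that $\kappa$ is attained. By (P4) we obtain the vectors $\Psi_x$, in a space which is infinite dimensional because $T$ has infinite rank. By (\ref{cov}) and (P2), the formula for $\pi_k$ defines a group of isometries and $\Psi_x$ is continuous in $x$. Strong continuity also follows from (P2), since $[\pi_k(g)u,\Psi_y]=[u,\pi_k(g^{-1})\Psi_y]$.

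As $s\to+\infty$, one has $h_{-s}y\to-o$ for $y\ne o$. The formula for $j(h_{-s},y)$ gives, for all $y\in S$,
\[
e^{-st}\pi_k(h_{-s})\Psi_y\to2^{-t}k(y,o)\Psi_{-o}.
\]
The vector $\Psi_o$ is neutral, and $e^{-2st}[u,u]\to0$. Hence (P2) yields, for every $u$,
\begin{equation}\label{lim}
e^{-st}\pi_k(h_s)u\ \longrightarrow\ 2^{-t}\eta\,[u,\Psi_{-o}]\,\Psi_o .
\end{equation}
A nonzero closed invariant subspace contains a vector $u$ with $[u,\Psi_{-o}]\ne0$, because $G$ is transitive on $S$. By (\ref{lim}) it contains $\Psi_o$, hence all the $\Psi_x$. So $\pi_k$ is proper.

Eq.~(\ref{lim}) also shows that the representation determines $t$ and the line $\C\Psi_o$. It therefore determines the character $\chi(\cdot,o)$, and hence $k$. A bounded operator commuting with $\pi_k$ preserves this cyclic line, and is a scalar.

{\em ii)} Consider the continuous functions $[\pi(g)v,v]$ and $\chi(g,o)k(go,o)$. Under $g\mapsto p_1gp_2$, with $p_1,p_2\in P$, both are multiplied by $\chi(p_2,o)/\overline{\chi(p_1,o)}$, and neither vanishes at $w$. Since $\Omega$ is dense, the first is $c$ times the second, with $c\ne0$. Both turn into their complex conjugates under $g\mapsto g^{-1}$, so $c$ is real.

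The vectors $v_x=\chi(g,o)^{-1}\pi(g)v$, where $x=go$, are well defined and continuous in $x$. They satisfy $[v_x,v_y]=c\,k(x,y)$ and $\pi(g)v_x=\chi(g,x)v_{gx}$. Their components along the modes,
\[
u_h=\int_S\overline{h(x)}\,v_x\,dx\in\Pi,
\]
satisfy $[u_h,u_{h'}]=c\,(Th',h)_{L^2}$. By (P1), $cT$ has only finitely many negative eigenvalues.

If $\pi$ is proper, the $v_x$ are total, so $T$ has infinite rank by (P1). Then $k$ is admissible, with $\eta$ the sign of $c$. By (P2) the map $|c|^{1/2}\Psi_x\mapsto v_x$ extends to an equivalence. \qed

The representations (R) form the spherical series of \cite{DP,MP}. Those of type (C) are the continuation of the scalar holomorphic discrete series and its conjugate; for $0<t<1$ they give the actions of \cite{Mo}. The series (S) consists of principal series representations of the universal cover of $SL(2,\R)$, for which see \cite{S,RS}.

\section{Pontryagin representations of semisimple groups}

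\begin{Theorem}
Let $G$ be a simply connected semisimple Lie group. Its proper representations are, up to equivalence, exactly the products $\pi_k\otimes\tau$. Here $\pi_k$ is a representation of type {\rm(R)}, {\rm(C)} or {\rm(S)} of one simple factor of $G$, $\tau$ is an irreducible unitary representation of the product of the compact factors, and the remaining factors act trivially. The representation determines the simple factor, the kernel $k$ and the class of $\tau$. Its index is the index of $k$ multiplied by $\dim\tau$.
\end{Theorem}
\Pf A closed invariant subspace of $\pi_k\otimes\tau$ is stable under $1\otimes\mathrm{End}(\tau)$. It is therefore of the form $V\otimes\tau$, and Proposition 5 shows that the product is proper. Uniqueness follows by restricting to the compact factors and applying Proposition 5 to the multiplicity space.

For the converse, Proposition 3 allows us to assume that $G$ is simple of real rank one. Let $\pi$ be proper, and let $E,\lambda,v,\Lambda$ be as in Sect.~1. Consider the sesquilinear form $B(u,u')=[\pi(w)u,u']$ on $E$. It is not zero, since otherwise the function (\ref{f}) would vanish on $\Omega$. It satisfies
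\begin{equation}\label{B}
B(\pi(m)u,u')=B(u,\pi(wm^{-1}w^{-1})u'),\qquad m\in MA.
\end{equation}
By irreducibility of $E$, the form $B$ is nondegenerate, for every choice of the representative $w$. Since $w$ inverts $A$, eq.~(\ref{B}) shows that $\lambda$ is real.

If $\g=\su(1,1)$, then $M$ is central and $E$ is a line. The group $P$ acts on it by one of the characters $\chi(\cdot,o)$, and Proposition 5 gives the result.

In all other cases $G/P$ is a sphere of dimension at least two. So $P$ is connected, and $E$ is the irreducible $(\fm+\fa)$-module with highest weight $\Lambda$. We first show:
\begin{equation}\label{nd}
\Lambda\ \mbox{is not a dominant integral weight of}\ \g_\C.
\end{equation}
Otherwise, let $(\rho,F)$ be the finite dimensional irreducible representation of $G$ with highest weight $\Lambda$, and identify the $P$-modules $E$ and $F^N$. Since $F=\rho(w)F^N\oplus\fn F$, there is an $N$-invariant linear form $\ell$ on $F$ with $\ell(\rho(w)u)=B(u,v)$ for all $u\in E$. Then $f(g)=\ell(\rho(g)v)$ on $\Omega$, and by continuity on $G$. This was excluded after eq.~(\ref{f}).

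We now test $E$ on small subalgebras. For a root $\beta$ positive on $\fa$, let $\bar\beta$ be the conjugate root, which equals $\beta$ on $\fa$ and $-\beta$ on $\ft$. Suppose that the roots in $\Z\beta+\Z\bar\beta$ form a system of type $A_1\times A_1$ or $A_2$, with simple roots $\beta,\bar\beta$. The corresponding root spaces generate the complexification of a subalgebra $\fs\subset\g$, which contains $\fa$ and is stable under the Cartan involution. In the two cases $\fs\simeq\so(3,1)$ and $\fs\simeq\su(2,1)$, respectively. Its minimal parabolic subalgebra is
\[
\R\,i(\beta^\vee-\bar\beta^\vee)+\fa+(\fs\cap\fn),\qquad i(\beta^\vee-\bar\beta^\vee)\in\ft .
\]
We pull $\pi$ back to the simply connected group $G_\fs$ with Lie algebra $\fs$. Its minimal parabolic subgroup is connected, and acts by a character on each weight vector of $E$.

\begin{Lemma}
Let $\Lambda'$ be any weight of $\fh$ in $E$, and put $b=\Lambda'(\beta^\vee)$, $a=\Lambda'(\bar\beta^\vee)$. Then $a,b$ are real and $a+b>0$. In type $A_1\times A_1$, either $a=b$ or $a,b\in\N$. In type $A_2$, either $ab=0$ or $a,b\in\N$.
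\end{Lemma}
\Pf The weight $\Lambda'$ is real on $\fa+i\ft$, and $\beta^\vee+\bar\beta^\vee$ lies in the positive chamber of $\fa$. This gives the first assertion, by Proposition 2.

In type $A_1\times A_1$, choose $w$ in the image of $G_\fs$. It inverts the circle generated by $i(\beta^\vee-\bar\beta^\vee)$. If $a\ne b$, eq.~(\ref{B}) gives $B(u,u)=0$ for a vector $u$ of weight $\Lambda'$. Then $[\pi(g)u,u]$ vanishes on the open Bruhat cell of $G_\fs$, hence on $G_\fs$. The span of $\pi(G_\fs)u$ is thus neutral and finite dimensional. As $u$ is a highest weight vector in it, $a,b\in\N$.

In type $A_2$, the root $\beta+\bar\beta$ vanishes on $\ft$. Choose $w$ in the subgroup with Lie algebra $\mathfrak{sl}(2,\R)$ attached to this root, so that $w$ centralizes $\ft$. By (\ref{B}), distinct weight spaces of $E$ are orthogonal for $B$, so $B$ is nondegenerate on each of them. Hence some vector $u$ of weight $\Lambda'$ has $B(u,u)\ne0$. It satisfies the hypotheses of Proposition 5\,{\em ii)} for $G_\fs$, with parameters $a,b$ in one order or the other. The last assertion of Proposition 4, with $n=2$, completes the proof of the Lemma. \qed

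We go through the remaining algebras of real rank one. Since $\Lambda$ is dominant integral for $\fm$, only the simple roots outside $\fm$ matter in (\ref{nd}).

\medskip\noindent
{\em a)} $\g=\so(n,1)$, $n\ge3$. Use the standard coordinates $\e_0,\e_1,\dots$, with $\e_0$ vanishing on $\ft$, and write $\Lambda=(t,\Lambda_1,\dots)$. The roots $\beta=\e_0-\e_1$ and $\bar\beta=\e_0+\e_1$ are of type $A_1\times A_1$, and they include all the simple roots outside $\fm$. If $\Lambda_1\ne0$, the Lemma gives $t\pm\Lambda_1\in\N$, contrary to (\ref{nd}). So $\Lambda_1=0$, and $M$ acts trivially on $E$. Thus $E$ is a line with character $j(\cdot,o)^t$, and by Proposition 5 the representation is of type (R).

\medskip\noindent
{\em b)} $\g=\su(n,1)$, $n\ge2$. The roots are $\e_i-\e_l$ with $0\le i,l\le n$, and those of $\fm$ have $1\le i,l\le n-1$. Write $\Lambda=(\Lambda_0,\dots,\Lambda_n)$, modulo constants. Then $\Lambda_1\ge\dots\ge\Lambda_{n-1}$, with integer differences, and permuting these entries gives weights of $E$.

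The roots $\beta=\e_0-\e_1$ and $\bar\beta=\e_1-\e_n$ are of type $A_2$. The Lemma applies to the pair $(\Lambda_0-x,\,x-\Lambda_n)$, for both $x=\Lambda_1$ and $x=\Lambda_{n-1}$. In either of its alternatives both numbers are nonnegative, so $\Lambda$ is dominant. By (\ref{nd}), neither pair consists of integers. Hence $\Lambda_1$ and $\Lambda_{n-1}$ belong to $\{\Lambda_0,\Lambda_n\}$. If they were different, we would have $\Lambda_1=\Lambda_0$ and $\Lambda_{n-1}=\Lambda_n$, and $\Lambda$ would be integral.

So $\Lambda_1=\Lambda_{n-1}$, and $E$ is a line with a character $\chi(\cdot,o)$ for which $ab=0$. By Proposition 5 the representation is of type (C).

\medskip\noindent
{\em c)} $\g=\mathfrak{sp}(n,1)$, $n\ge2$, or $\g=\mathfrak f_{4(-20)}$. There is exactly one simple root $\beta$ outside $\fm$. In the standard coordinates of $C_{n+1}$ and $F_4$, the roots of $\fm$ are those orthogonal to $\e_1+\e_2$ and to $\e_1$, respectively, and
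\[
\begin{array}{lll}
C_{n+1}: & \beta=\e_2-\e_3, & \bar\beta=\e_1+\e_3,\\[2pt]
F_4: & \beta=\frac12(\e_1-\e_2-\e_3-\e_4), & \bar\beta=\frac12(\e_1+\e_2+\e_3+\e_4).
\end{array}
\]
Both pairs are of type $A_2$. The difference $\bar\beta^\vee-\beta^\vee$ equals $(\e_1-\e_2)^\vee+2(2\e_3)^\vee$ in the first case and $\e_2^\vee+\e_3^\vee+\e_4^\vee$ in the second. It is thus a sum of positive coroots of $\fm$. For $\Lambda'=\Lambda$ this gives $a\ge b$, and hence $a>0$. The Lemma now forces $b=\Lambda(\beta^\vee)\in\N$, contrary to (\ref{nd}). These groups have no proper representation.

\medskip
Since $\mathfrak{sp}(1,1)\simeq\so(4,1)$, all cases are covered. \qed

\section{Connected locally compact groups and real spaces}

We now remove the assumption of semisimplicity.

\begin{Theorem}
A proper representation of a connected locally compact group factors through a Lie quotient. Let $G$ be the universal cover of this quotient. Then the representation of $G$ is equivalent to
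\[
(\pi_k\circ\sigma)\otimes\tau .
\]
Here $\sigma$ is a continuous homomorphism of $G$ onto the universal cover of $SO_0(n,1)$ or $SU(n,1)$, $\pi_k$ is of type {\rm(R)}, {\rm(C)} or {\rm(S)}, and $\tau$ is a finite dimensional irreducible unitary representation of $G$. Conversely, every such product is a proper representation of $G$.
\end{Theorem}
\Pf By the Gleason--Yamabe theorem \cite{MZ}, every neighbourhood of the identity contains a compact normal subgroup $C$ with Lie quotient. Fix $u\ne0$. For $C$ small enough, $\int_C\pi(c)u\,dc\ne0$. The $C$-fixed vectors then form a nonzero closed invariant subspace, so $C$ acts trivially.

Let $G=R\rtimes G_s$ be a Levi decomposition of the universal cover. By Proposition 1 and irreducibility, $R$ acts by a $G$-invariant character, which is unitary. It extends to a character of $G$ trivial on $G_s$. The restriction of $\pi$ to $G_s$ is proper, and Theorem 1 applies. The character is absorbed in $\tau$.

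Conversely, $\sigma$ maps a simple factor $G_1$ of $G_s$ isomorphically onto its target. A noncompact connected simple Lie group has no nontrivial finite dimensional unitary representation. So $\tau$ is trivial on $G_1$ and irreducible on $\ker\sigma$. Irreducibility of the product follows as in Theorem 1. \qed

In particular, a connected Lie group has no proper representation unless its Lie algebra has a quotient $\so(n,1)$, $n\ge2$, or $\su(n,1)$. For the universal cover of $SU(n,1)$ with $n\ge2$, the proper representations of index one are exactly those of type (C) with $0<t<1$.

The theorem also gives the constituents of an arbitrary representation. Let $V$ be a maximal neutral invariant subspace, which is finite dimensional by (P1). In $V^\perp/V$ every closed invariant subspace is nondegenerate, hence has an invariant complement. Split off a maximal positive closed invariant subspace, which exists by Zorn's lemma. In its complement every nonzero closed invariant subspace has positive index. Thus $V^\perp/V$ is the orthogonal sum of a unitary representation and of at most $\kappa$ irreducible ones, each finite dimensional or given by Theorem 2.

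Finally we consider real Pontryagin spaces, to which Definition 1 applies without change. Write $\mathrm{Isom}(\mathbf H^n)$ for the subgroup of $O(n,1)$ preserving the forward light cone. For a kernel of type (R), the formulas of Proposition 5 are real and make sense on $\mathrm{Isom}(\mathbf H^n)$. They define a real representation $\pi_t^\R$ of this group on the closed real span of the $\Psi_x$.

\begin{Theorem}
Every real proper representation of a connected locally compact group is a real form of a representation in Theorem 2, or such a representation regarded as a real one.

For $n\ge3$, the real proper representations of $SO_0(n,1)$ are exactly the restrictions of the $\pi_t^\R$, with $t>0$ and $t\notin\N$. Those of $\mathrm{Isom}(\mathbf H^n)$ are exactly the $\pi_t^\R$ and their products with the orientation character. For either group, the indices which occur are the numbers $\binom{n-1+r}{r}$, $r\in\N$.
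\end{Theorem}
\Pf Let $\pi$ be real and proper on $\Pi$. Its complexification has no nonzero finite dimensional invariant subspace, so all its closed invariant subspaces are nondegenerate.

A bounded selfadjoint operator on $\Pi$ commuting with $\pi$ is a scalar. Indeed, by (P3) its complexification has an eigenvalue. This eigenvalue is real, since otherwise the eigenspace would be neutral, hence finite dimensional, and invariant. The real eigenspace is then all of $\Pi$.

Suppose that $\Pi_\C$ has a closed invariant subspace $\Pi'\ne0,\Pi_\C$, with orthogonal projection $Q$. Then $Q+\bar Q$ is a scalar, and this scalar is $1$ because $Q$ and $\bar Q$ are nontrivial projections. So $\Pi_\C$ is the orthogonal sum of $\Pi'$ and $\bar\Pi'$. As this holds for every such $\Pi'$, each of them is irreducible. It has half the index of $\Pi$, so it is proper, and $\Pi$ is $\Pi'$ regarded as a real space. This proves the first assertion.

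For $SO_0(n,1)$, Theorem 1 leaves only the type (R). These representations have the real form $\pi_t^\R$, so they are reducible when regarded as real ones. Since their commutant is scalar, the real form is unique up to a phase.

Let now $\pi$ be a real proper representation of $\mathrm{Isom}(\mathbf H^n)$, and $g$ a reflection. The identity component has index two, so it has no nonzero finite dimensional invariant subspace. Suppose that it has a nontrivial closed invariant subspace $\Pi'$, with projection $Q$. The preceding argument, applied to $Q+\pi(g)Q\pi(g)^{-1}$, shows that $\Pi=\Pi'\oplus\pi(g)\Pi'$, with $\Pi'$ proper. So $\pi$ is induced from the restriction of some $\pi_t^\R$. Since that restriction extends to the whole group, the induced representation is reducible, a contradiction.

Hence the restriction of $\pi$ to the identity component is proper, and we may identify it with that of some $\pi_t^\R$. The operator $\pi_t^\R(g)^{-1}\pi(g)$ is a real isometry commuting with this restriction, so it is $\pm1$. The indices are given by Proposition 4. \qed

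\end{document}
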